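# Non-real interior transmission eigenvalues without spherical symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Non-real interior transmission eigenvalues of a non-absorbing medium have been known to exist only under spherical symmetry. We prove that they form a positive proportion of the spectrum for every smooth strictly star-shaped domain and every constant index $n\ne1$, and more generally for indices that are suitably monotone along rays. For an arbitrary smooth domain, we prove that almost every index with nonzero boundary contrast has infinitely many non-real eigenvalues, and we obtain an asymptotic law for their imaginary parts. We also obtain the remainder $O(r^{d-1})$ in the Weyl law for all transmission eigenvalues.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded connected domain with $C^\infty$ boundary $\Gamma$ and outer unit normal $\nu$. Call $n\in C^\infty(\overline\Omega)$ *admissible* if $n>0$ and $n\neq1$ at every point of $\Gamma$. A number $k\neq 0$ is a *transmission eigenvalue* if
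$$(\Delta+k^2n)u_1=0,\qquad(\Delta+k^2)u_2=0,\qquad u_1-u_2\in H_0^2(\Omega)$$
has a nonzero solution $\mathbf u=(u_1,u_2)\in L^2\oplus L^2$. Its multiplicity is the algebraic multiplicity of $k^2$ for the operator $A_n=(-n^{-1}\Delta)\oplus(-\Delta)$ with domain
$$\mathcal D=\{\mathbf u\in L^2\oplus L^2:\ \Delta u_j\in L^2,\ u_1-u_2\in H^2_0\}.$$

Among the eigenvalues with $1<\operatorname{Re}k\le r$, let $N(r)$ count all of them and $N_{\rm nr}(r)$ the non-real ones. Let $N_{\mathbb R}(r)$ count the real ones, this time with *geometric* multiplicity. Put $n_1=n$, $n_2=1$ and
$$\tau_j=(2\pi)^{-d}\operatorname{vol}\{|\xi|\le 1\}\int_\Omega n_j^{d/2}\,dx .$$

### Previous results

Infinitely many real eigenvalues exist (Cakoni–Gintides–Haddar [CGH]; see [CV] for the general case). Lakshtanov and Vainberg [LV] proved a Weyl law for a *signed* count of them, which bounds $N_{\mathbb R}$ from below. Pham and Stefanov [PS] found the asymptotics of $N_{\mathbb R}$ for a ball with constant index.

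Petkov and Vodev [PV2] proved that the eigenvalues of a homogeneous ball lie in a horizontal strip. Vodev [V] extended this to all domains and admissible indices. Together with [PV1], this gives $N(r)=(\tau_1+\tau_2)r^d+O_\delta(r^{d-1+\delta})$ for every $\delta>0$. Removing $\delta$ is posed as an open problem in [V, §2].

These results do not decide whether any non-real eigenvalue exists. Existence is known for spherically stratified media (Leung–Colton [LC], Colton–Leung–Meng [CLM]). For other scatterers it is an open problem, stated explicitly by Pieronek and Kleefeld [PK], who also collect the numerical evidence. The 2026 survey [CV] likewise reports existence for this problem only in the spherically symmetric case.

### New results

For constant $n$, let $Z(r)$ be the sum, over real eigenvalues $k\in(1,r]$, of the dimensions of the spaces of eigenpairs with $u_1|_\Gamma=0$. For non-constant $n$ put $Z=0$. Thus $Z=0$ unless $n$ is constant and equal to a ratio of two Dirichlet eigenvalues of $-\Delta$.

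**Theorem 1.** *Suppose $x\cdot\nu>0$ on $\Gamma$. Let $n$ be admissible, let $\epsilon=\pm1$ be the sign of $n-1$ on $\Gamma$, and suppose $\epsilon\,x\cdot\nabla n\le0$ in $\Omega$. Then*
$$N_{\mathbb R}(r)=|\tau_1-\tau_2|r^d+O(r^{d-1}),\tag{1.1}$$
$$N_{\rm nr}(r)=2\min(\tau_1,\tau_2)r^d-2Z(r)+O(r^{d-1}).\tag{1.2}$$
*In all cases $\liminf_{r\to\infty} r^{-d}N_{\rm nr}(r)>0$.*

This covers every smooth convex domain with every constant index $n\ne1$.

For general $\Omega$ and smooth $n>0$, let $\mathcal I$ be the open set of $s>0$ such that $s^2n$ is admissible. For $s\in\mathcal I$ define
$$\kappa(s)=\frac1{\pi(2\pi)^{d-1}}\int_{\{(x,\xi)\in T^*\Gamma:\ |\xi|^2<\min(1,s^2n)\}}
\log\frac{\sqrt{s^2n-|\xi|^2}+\sqrt{1-|\xi|^2}}{\big|\sqrt{s^2n-|\xi|^2}-\sqrt{1-|\xi|^2}\big|}\,dx\,d\xi .$$
This function is continuous and strictly positive.

**Theorem 2.** *For every $\Omega$, every smooth $n>0$ and almost every $s\in\mathcal I$, the transmission eigenvalues of the index $s^2n$ satisfy*
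$$\lim_{r\to\infty}\frac1{\log r}\sum_{1<\operatorname{Re}k\le r}\frac{|\operatorname{Im}k|}{|k|^d}=\kappa(s).\tag{1.3}$$
*For these $s$, we have $N_{\rm nr}(r)=r^{d-o(1)}$ and $\limsup r^{-d}N_{\rm nr}(r)>0$. Moreover, the indices with infinitely many non-real eigenvalues contain a dense $G_\delta$ subset of the admissible indices in $C^\infty(\overline\Omega)$.*

**Theorem 3.** *For every $\Omega$ and every admissible $n$,*
$$N(r)=(\tau_1+\tau_2)r^d+O(r^{d-1}).$$

Outside the setting of Theorem 1, we do not prove existence for the exceptional values of $s$.

### Method

The key idea of [PV2] is that the Dirichlet-to-Neumann map is close in norm to a square-root symbol as soon as the frequency is a large *constant* distance from the real axis. There it is used to exclude eigenvalues. We use it, in the general form proved in [V], to produce them.

We give the two media independent frequencies $\lambda,\mu$. The symbol of the difference of the two maps changes when $\mu$ moves to the opposite half-plane. Since there are no eigenvalues with $\operatorname{Im}\lambda>0>\operatorname{Im}\mu$, this change can be carried down to real frequencies, where a Littlewood-type formula converts it into (1.3). The same determinant gives Theorem 3. Theorem 1 then follows by counting the real eigenvalues with a Rellich identity.

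Our determinant is a two-frequency variant of the one in [PV1]. Plurisubharmonic dependence on a parameter was used for resonances by Christiansen [Ch], and our averaging resembles the Jessen function of an almost periodic function. The index count in §6 follows the method of Friedlander and of Lakshtanov–Vainberg. For the disk, identity (6.1) and the triple eigenvalues of Lemma 6.1 appear in [PK].

## 2. Results used

Let $\Sigma_j$ be the set, with multiplicities, of $\lambda>0$ such that $\lambda^2$ is a Dirichlet eigenvalue of $-n_j^{-1}\Delta$. Let $N_j$ be its counting function. For small $h>0$, let $P_j$ be the Dirichlet realization of $-h^2n_j^{-1}\Delta$ on $L^2(\Omega,n_jdx)$. Put
$$\mathcal N_j(z)f=h\partial_\nu u,\qquad\text{where } (h^2\Delta+zn_j)u=0,\quad u|_\Gamma=f.$$
We use semiclassical Sobolev spaces $H^m_h$, the classes $\Psi_h^m$, and $\Lambda=(1-h^2\Delta_\Gamma)^{1/4}$. The trace norm is $\|\cdot\|_1$.

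**(A)** [SV, Theorem 1.2.1]. We have $N_j(r)=\tau_jr^d+O(r^{d-1})$.

**(B)** [PV1, §3]. For $k\ne0$ the operator $A_n-k^2$ is Fredholm of index zero, and the eigenvalues are discrete. Let $T_0(k)=\mathcal N_1(h^2k^2)-\mathcal N_2(h^2k^2)$. For a small circle around $k_0$, where $\operatorname{Re}k_0>0$, the number $\operatorname{tr}\frac1{2\pi i}\oint T_0^{-1}T_0'\,dk$ equals the multiplicity of $k_0$ as a transmission eigenvalue minus its multiplicities in $\Sigma_1$ and $\Sigma_2$.

**(C)** [V, Theorems 1.2 and 2.1]. The eigenvalues with $\operatorname{Re}k>1$ have bounded imaginary parts. Furthermore, define $h$ by $\operatorname{Re}(h\lambda)^2=1$. For each small $\delta>0$,
$$\Big\|\mathcal N_j(h^2\lambda^2)-\operatorname{Op}_h\Big((1-\chi_\delta)\sqrt{|\xi|^2-h^2\lambda^2n_j}\Big)\Big\|_{L^2\to L^2}\le C\delta$$
when $\operatorname{Re}\lambda\ge C_\delta$ and $C_\delta\le|\operatorname{Im}\lambda|\le(\operatorname{Re}\lambda)^{1/2}$. The root has positive real part. The cutoff $\chi_\delta$ equals $1$ near $|\xi|^2=n_j$ and is supported where $\big||\xi|^2/n_j-1\big|\le2\delta^2$.

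**(D)** We use two standard consequences of elliptic parametrix constructions; see [LU] and [PV1, §2].

First, for smooth $q,q'>0$, the semiclassical Dirichlet-to-Neumann map $\mathcal N[q]$ of $h^2\Delta-q$ lies in $\Psi_h^1$, and
$$\mathcal N[q]-\mathcal N[q']-\tfrac12(q-q')\Lambda^{-2}\in\Psi_h^{-2}.\tag{2.1}$$
Indeed, factorization at the boundary gives the symbol $\sum h^lr_l(x,\xi,t^2)$ for the potential $t^2q$, with $r_0=(|\xi|^2+t^2q)^{1/2}$. Each $r_l$ is homogeneous of degree $1-l$ in $(\xi,t)$, smooth in $t^2$ for $\xi\ne0$, and independent of $q$ at $t=0$. Hence its $q$-dependent part has order $-1-l$ in $\xi$.

Second, for each $R$ there is $R_1$ such that, uniformly over normalized eigenfunctions $e$ of $P_j$ with eigenvalue at most $R$,
$$\big\|\mathbf 1(-h^2\Delta_\Gamma>R_1^2)\,h\partial_\nu e\big\|_{H^1_h}=O(h^\infty).\tag{2.2}$$
This is Green's formula applied to $e$ and the Poisson parametrix in the elliptic region.

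Two further results are quoted in §7.

## 3. A determinant with two frequencies

Fix a compact interval $I\subset\mathcal I$ and put
$$\mathcal C=\{(sb,b):\ s\in I,\ \tfrac12\le b\le4\}.$$
Let $\mathcal W\subset\mathbb C^2$ be a small conjugation-invariant neighbourhood of $\mathcal C$. For $p=(\lambda,\mu)\in h^{-1}\mathcal W$, write $z=h^2\lambda^2$, $w=h^2\mu^2$ and
$$T(p)=\Lambda\big(\mathcal N_1(z)-\mathcal N_2(w)\big)\Lambda,\qquad m(p)=\tfrac12(w-zn)|_\Gamma .$$
We take $\mathcal W$ so small that $|m|\ge c_0>0$ and $\operatorname{Re}h\lambda,\operatorname{Re}h\mu\ge c_0$.

### 3.1. Construction

Let $h^{1/2}G_j$ be the Poisson operator of $h^2\Delta-n_j$. Green's formula gives
$$G_j^*=-h^{1/2}(h\partial_\nu)(P_j+1)^{-1}.$$
By elliptic regularity and the trace theorem, $G_j^*=O(1):H_h^l(\Omega)\to H_h^{l+1/2}(\Gamma)$ for $l\ge0$. By duality, $G_j=O(1):H_h^{-1/2}\to L^2$. The resolvent identity gives
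$$\mathcal N_j(z)=\mathcal N_j(-1)-(z+1)G_j^*G_j-(z+1)^2G_j^*(P_j-z)^{-1}G_j.\tag{3.1}$$

Fix $R>1+\sup(|z|+|w|)$ and put
$$B_j=\mathbf 1(P_j\le R)G_j\Lambda,\qquad S_j(z)=-(z+1)^2B_j^*(P_j-z)^{-1}B_j,\qquad S=S_1(z)-S_2(w).$$
The rank of $S$ is $O(h^{-d})$. We claim that
$$T=m+K+S,\qquad K\text{ holomorphic in }p,\qquad K=O(1):L^2\to H_h^1.\tag{3.2}$$

To see this, write $\equiv$ for equality modulo operators with the stated properties of $K$. After multiplication by $\Lambda$ on both sides, the part $P_j>R$ of the last term of (3.1) is $\equiv0$, because $\mathbf 1(P_j>R)(P_j-z)^{-1}=O(1):L^2\to H^2_h$. Next, (3.1) at $z=-2$ and (2.1) give $\Lambda G_j^*G_j\Lambda\equiv n_j/2$. Using (2.1) once more,
$$T-S\equiv\tfrac12\big(n_1-n_2-(z+1)n_1+(w+1)n_2\big)=m.$$
This proves (3.2). Since $K(p)^*=K(\bar p)$, we also have $K=O(1):H_h^{-1}\to L^2$.

Let $\Pi=\mathbf 1(-h^2\Delta_\Gamma\le R_1^2)$ and $Q=1-\Pi$. For a large fixed $R_1$, the last bound and (2.2) give
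$$\operatorname{rank}\Pi=O(h^{1-d}),\qquad\|KQ\|\le c_0/2,\qquad\|B_jQ\|=O(h^\infty).\tag{3.3}$$
Thus $T=E+F$, where $E=m+KQ$ is holomorphic with uniformly bounded inverse and $F=K\Pi+S$ has finite rank. After shrinking $\mathcal W$, Cauchy's estimate gives $\|E(p)-E(p')\|\le Ch|p-p'|$. Define
$$Y=E^{-1}T=1+E^{-1}F,\qquad g=\det Y,\qquad U=h^{d-1}\log|g| .$$

### 3.2. Continuous symbols

Consider continuous functions $a=a_\infty(x)+a_0(x,\xi)$ on $T^*\Gamma$ with $a_0\to0$ at infinity. Along a sequence $h\to0$, say that $A_h$ *has symbol* $a$ if for every $\delta>0$ there is $a'\in C^\infty(\Gamma)+C_c^\infty(T^*\Gamma)$ with
$$\sup|a-a'|<\delta,\qquad\limsup\|A_h-\operatorname{Op}_h(a')\|<\delta.$$
By the usual calculus, this notion respects sums, products and adjoints. If $\inf|a|>0$, then $A_h$ is eventually invertible and its inverse has symbol $1/a$.

Call $A_h$ *thin* if it is the sum of an operator of rank $O(h^{1-d})$ and an operator of trace norm $O(h^\infty)$. In that case
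$$\|A_h\|_1\le Ch^{1-d}(\|A_h\|+o(1)).\tag{3.4}$$
For smooth $q$ supported in a fixed compact set, $\operatorname{Op}_h(q)$ is thin, with a rank bound depending only on that set.

**Lemma 3.1.** *Suppose $A_h-1$ is thin and $A_h$ has symbol $a$, where $\inf|a|>0$ and $a-1$ has compact support. Then*
$$h^{d-1}\log|\det A_h|\to(2\pi)^{1-d}\int\log|a|\,dx\,d\xi.$$

*Proof.* The operator $X=A_h^*A_h-1$ is thin and has symbol $|a|^2-1$. Its spectrum lies in a fixed compact subset of $(-1,\infty)$. For $l\ge1$, approximate the symbol of $X^l$ by smooth functions with a common compact support. By (3.4) and the trace formula for $\operatorname{Op}_h$,
$$h^{d-1}\operatorname{tr}X^l\to(2\pi)^{1-d}\int(|a|^2-1)^l.$$
Now $2\log|\det A_h|=\operatorname{tr}\log(1+X)$. Approximate $x^{-1}\log(1+x)$ uniformly by polynomials and use $\|X\|_1=O(h^{1-d})$. ∎

Call a sequence of pairs $(h,p)$ *remote of type $\pm$*, with limit $(a,b)\in\mathcal C$, if
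$$h\to0,\quad hp\to(a,b),\quad\operatorname{Im}\lambda\to+\infty,\quad\operatorname{Im}\mu\to\pm\infty,\quad|\operatorname{Im}p|\le h^{-1/3}.$$
Let $\rho_j^\pm(a)=\sqrt{|\xi|^2-(a\pm i0)^2n_j}$. This equals $\mp i\sqrt{a^2n_j-|\xi|^2}$ where $|\xi|^2<a^2n_j$.

**Lemma 3.2.** *Along a remote sequence of type $\pm$, the operators $S_1,S_2$ are bounded, $F$ is thin, and $T$ has symbol*
$$t_\pm=\langle\xi\rangle\big(\rho_1^+(a)-\rho_2^\pm(b)\big),\qquad\inf|t_\pm|>0.$$

*Proof.* The resolvents in $S_j$ are $O(h^{-1})$. So (3.3) gives $S_j=\Pi S_j\Pi+O(h^\infty)$ in trace norm, and $F$ is thin.

Let $\chi=\chi_0(-h^2\Delta_\Gamma/R_2^2)$, where $R_2>R_1$ and $\chi_0\in C_c^\infty$ equals $1$ on $[0,1]$. Apply (C), rescale $h$, and let $\delta\to0$. This shows that $\chi\Lambda\mathcal N_j\Lambda\chi$ has symbol $\chi_0(|\xi|^2/R_2^2)^2\langle\xi\rangle\rho_j$, with the appropriate sign and argument in $\rho_j$. In particular it is bounded, and then (3.1) shows that $S_j$ is bounded.

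By (3.2), the norm of $(T-m)-\chi(T-m)\chi$ is $O(1/R_2)+O(h^\infty)$. Letting $R_2\to\infty$ identifies the symbol of $T$. The lower bound follows from $(\rho_1-\rho_2)(\rho_1+\rho_2)=b^2-a^2n\ne0$. ∎

### 3.3. Properties of the determinant

**Proposition 3.3.** *There is $L\ge1$ such that the following hold for small $h$, uniformly in $s\in I$.*

**(a)** *The order of $g(sk,k)$ at $k$ equals the multiplicity of $k$ as an eigenvalue for $s^2n$, minus the multiplicities of $sk$ in $\Sigma_1$ and of $k$ in $\Sigma_2$. Also $g(\bar p)=\overline{g(p)}$, and $g$ is holomorphic and nonzero where $\operatorname{Im}\lambda>0>\operatorname{Im}\mu$.*

**(b)** *In the range $\frac12\le h\operatorname{Re}k\le4$, there are no eigenvalues with $L\le|\operatorname{Im}k|\le h^{-1/4}$. In the same range, $\arg g(sk,k)$ changes by $O(h^{1-d})$ along any segment of $\operatorname{Im}k=\pm L$.*

**(c)** *Fix $D>0$ and let $p_0=(sk_0,k_0)\in h^{-1}\mathcal C$. On the polydisc of radius $D$ about $p_0$, $U$ is a difference of two plurisubharmonic functions with $L^1$ norms $O_D(1)$. The disc $|k-k_0|\le D$ contains $O_D(h^{1-d})$ eigenvalues. Along any segment in this disc avoiding zeros and poles, $\arg g(sk,k)$ changes by $O_D(h^{1-d})$.*

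**(d)** *If $(h,p_\pm)$ are remote of types $\pm$ with the same limit $(s,1)$, then $U(p_-)-U(p_+)\to\pi\kappa(s)$.*

*Proof.* (a) The first assertion is (B), since $E$ is holomorphic and invertible. The second holds because all coefficients are real. For the third, $T=m+\text{compact}$ has index zero. If $u_1,u_2$ are the solutions with boundary value $\Lambda f\ne0$, then
$$h\operatorname{Im}\langle Tf,f\rangle=-\operatorname{Im}z\int n|u_1|^2+\operatorname{Im}w\int|u_2|^2<0.$$
So $T$ is invertible.

(b) Consider points $p=(sk,k)$ with $\frac12\le h\operatorname{Re}k\le4$ and $L\le\operatorname{Im}k\le h^{-1/4}$. There are $L,C,\eta>0$ such that, for small $h$ and all such points,
$$\|T^{\pm1}\|+\|S_1\|+\|S_2\|\le C,\qquad\|Y(p)Y(p')^{-1}-1\|\le\tfrac12\quad\text{if }h|p-p'|\le\eta.$$
Otherwise, letting $L,C\to\infty$ and $\eta,h\to0$ would give remote sequences contradicting Lemma 3.2. For the second inequality, note that two remote sequences with the same type and limit give the same symbol.

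At these points $\|F\|_1=O(h^{1-d})$. Since $Y^{-1}=1-T^{-1}F$, it follows that
$$|U(p)|\le C.\tag{3.5}$$
On a segment with $h|p-p'|\le\eta$, the change of $\log g$ is $\operatorname{tr}\log(Y(p)Y(p')^{-1})=O(h^{1-d})$. A bounded number of such segments covers the range. Conjugation handles the lower half-plane.

(c) Enlarge $D$ so that the polydisc contains $p_*=p_0+iL(s,1)$, and work on the polydisc of radius $4D$. Put $y=\min(1,|\operatorname{Im}\lambda|,|\operatorname{Im}\mu|)$.

Let $z_*$ be the value of $z$ at $p_*$, so that $\operatorname{Im}z_*\asymp h$. The operator $B_1^*(P_1-z_*)^{-1}B_1$ is bounded. Taking its imaginary part gives $\|(P_1-z_*)^{-1}B_1\|^2\le C/h$. By the resolvent identity,
$$\|B_1^*(P_1-z)^{-1}B_1\|\le C+\frac Ch|z-z_*|\,\|(P_1-\bar z_*)(P_1-z)^{-1}\|\le\frac Cy .$$
The same holds for the second medium. Hence $\|F\Pi\|\le C/y$, while $FQ=SQ$ has rank $O(h^{-d})$ and norm $O(h^\infty)/y$. The inequality $|\det(1+X+X')|\le\det(1+|X|)\det(1+|X'|)$ now gives
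$$U\le C\log(1+C/y)+Ch^{-1}\log(1+h^2/y)\le Cy^{-1/2}.\tag{3.6}$$

Let $q=\prod(\lambda-\lambda_i)\prod(\mu-\mu_i)$, the products running over the points of $\Sigma_1,\Sigma_2$ within $4D$ of the respective coordinates of $p_0$. By (A) there are $O(h^{1-d})$ factors. So $U''=h^{d-1}\log|q|$ is bounded above, bounded in $L^1$, and bounded below at $p_*$.

The product $qg$ is holomorphic, by Schur's determinant formula applied to the finite-dimensional resolvents in $S$. Thus $U'=U+U''$ is plurisubharmonic. By (3.6) and the sub-mean inequality, $U'\le C$ on the polydisc of radius $3D$. By (3.5), $U'(p_*)\ge-C$. The sub-mean inequality on the polydisc of radius $2D$ about $p_*$ then gives the $L^1$ bound.

Finally, restrict $qg$ to the line $\lambda=s\mu$, which contains $p_*$, enlarging $D$ as needed. Jensen's formula bounds the number of its zeros $k_i$ by $O(h^{1-d})$. By (a), these zeros are the eigenvalues. Landau's lemma writes the logarithmic derivative of $qg$ as $\sum(k-k_i)^{-1}+O(h^{1-d})$. Each $k_i$, and each factor of $q$, contributes at most $\pi$ to the change of argument along a segment.

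(d) The ratio $g(p_-)/g(p_+)$ is the determinant of
$$E(p_-)Y(p_-)Y(p_+)^{-1}E(p_-)^{-1}=T(p_-)T(p_+)^{-1}E(p_+)E(p_-)^{-1}.$$
This operator differs from $1$ by a thin operator and has symbol $t_-/t_+$. The symbol equals $1$ for $|\xi|\ge1$ and has modulus $1$ for $|\xi|^2\ge s^2n$. Elsewhere its modulus is the quotient in the definition of $\kappa$. Apply Lemma 3.1. ∎

## 4. Proof of Theorem 3

Take $s=1$ and $h=1/r$. By (C) and Proposition 3.3(b), for large $r$ all eigenvalues with $r\le\operatorname{Re}k\le3r$ have $|\operatorname{Im}k|<L$.

Apply the argument principle to $g(k,k)$ on a rectangle with horizontal sides on $\operatorname{Im}k=\pm L$ and vertical sides just to the right of $r$ and $2r$. Parts (a)–(c) of the proposition give
$$N(2r)-N(r)=\sum_{j=1}^2\big(N_j(2r)-N_j(r)\big)+O(r^{d-1}).$$
Sum dyadically and use (A). ∎

## 5. Proof of Theorem 2

It suffices to treat a closed dyadic interval $I\subset\mathcal I$. Fix $0\le\varphi\in C_c^\infty(-1,1)$ with $\int\varphi=1$. Put
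$$M(r,s)=r^{1-d}\sum_{|\operatorname{Im}k|<L}\varphi(\operatorname{Re}k-r)\,|\operatorname{Im}k|,$$
where the sum is over the eigenvalues for $s^2n$. By Proposition 3.3(c), $0\le M\le C$ for large $r$.

**Lemma 5.1.**

**(i)** *For large $r$ and $|t|\le2/r$,*
$$\int_{I\cap(I-t)}|M(r,s+t)-M(r,s)|\,ds\le C(r|t|)^{1/2}.$$

**(ii)** *Suppose $\ell\to\infty$, $\ell\le\ell'\le2\ell$, $r_0\ge\ell^2$, $s_0\to s_*$ and $[s_0,s_0+\ell'/r_0]\subset I$. Then the mean of $M$ over $[r_0,r_0+\ell]\times[s_0,s_0+\ell'/r_0]$ tends to $\kappa(s_*)$.*

*Proof.* For $s_0\in I$ and large $r_0$, take $h=1/r_0$ and set
$$u(\sigma,\zeta)=U\big((s_0+h\sigma)(r_0+\zeta),\ r_0+\zeta\big).$$
In the regions used below, this holomorphic change of variables and its inverse have bounded derivatives.

*Step 1: a formula for $M$.* Let $\theta\in C_c^\infty(\mathbb R)$ equal $1$ on $[0,L]$, and put $\psi(x+iy)=\varphi(x)\,y\,\theta(y)$. On the real axis, $\psi=0$ and $\partial_y\psi=\varphi$. Apply Green's formula in the upper half-plane. By Proposition 3.3(a),(b) and conjugation symmetry, for real $\sigma,x$,
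$$\pi(1+hx)^{d-1}M(r_0+x,s_0+h\sigma)=\int_{\operatorname{Im}\zeta>0}u(\sigma,x+\zeta)\,\Delta\psi(\zeta)\,dA(\zeta)+\int_{\mathbb R}u(\sigma,x+t)\varphi(t)\,dt.\tag{5.1}$$
Real zeros and poles contribute nothing. To check this, apply the formula to $\log|\zeta-a|$ and let $a$ tend to the real axis.

*Step 2: continuity in the mean.* Let $v$ be subharmonic on a disc. For translates of a real segment that stay in a fixed smaller disc,
$$\int|v(x+\eta)|\,dx\le C\|v\|_{L^1},\qquad\int|v(x+\eta)-v(x+\eta')|\,dx\le C|\eta-\eta'|^{1/2}\|v\|_{L^1}.$$
Indeed, the corresponding bounds for $\log|\zeta-a|$ are uniform in $a$, and the Riesz decomposition gives the general case.

Apply these estimates in each variable in turn to the two functions of Proposition 3.3(c). For $\eta,\eta'$ in any fixed bounded subset of $\mathbb C^2$ we obtain
$$\int_{\mathcal Q}|u(\cdot+\eta)|\le C,\qquad\int_{\mathcal Q}|u(\cdot+\eta)-u(\cdot+\eta')|\le C|\eta-\eta'|^{1/2}.\tag{5.2}$$
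This holds uniformly over real unit squares $\mathcal Q$ whose images lie within bounded distance of $h^{-1}\mathcal C$.

Take $r_0=r$ and $x=0$ in (5.1), and use (5.2). The integral in (i) over an interval of length $h$ is then $O(h(r|t|)^{1/2})$. Summing over $O(1/h)$ intervals proves (i).

*Step 3: the limiting mean.* Given a sequence as in (ii), let $V_h(\eta)$ be the mean of $u(\cdot+\eta)$ over the real box $[0,\ell']\times[0,\ell]$. By (5.2), these functions are locally bounded and equicontinuous on $\mathbb C^2$. It suffices to prove (ii) along any subsequence on which $V_h\to V$ locally uniformly.

Since $\ell,\ell'\to\infty$, (5.2) shows that $V$ is invariant under real translations. Average (5.1) over the box and use $\int\varphi''=0$. The mean of $\pi M$ tends to
$$V(0,0)+\int_0^\infty V(0,iy)\,(y\theta(y))''\,dy.\tag{5.3}$$

Let $\omega$ lie in a compact subset of the upper half-plane. For small $h$, the shift $\eta=(2s_*\omega,-\omega)$ moves the box into the region $\operatorname{Im}\lambda>0>\operatorname{Im}\mu$, where $U$ is pluriharmonic. Hence $V(2s_*\omega,-\omega)$ is harmonic in $\omega$. It depends only on $\operatorname{Im}\omega$, so it is affine in $\operatorname{Im}\omega$.

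Next, Proposition 3.3(d) implies
$$V(2is_*y,-iy)-V(0,iy')\to\pi\kappa(s_*)\qquad\text{as }y,y'\to\infty.\tag{5.4}$$
Suppose instead that the error stays above some $\delta>0$ along a sequence of pairs $(y,y')$. For each pair, choose $h$ sufficiently small and a point of the box at which the corresponding difference of values of $u$ has error above $\delta/2$. This produces two remote sequences contradicting (d).

By (5.4), the affine function $V(2is_*y,-iy)$ is bounded, hence constant. By continuity it equals $V(0,0)$. Therefore
$$V(0,iy')\to V(0,0)-\pi\kappa(s_*)\qquad\text{as }y'\to\infty.$$
The value of (5.3) does not depend on $\theta$, because $M$ does not. Replace $\theta(y)$ by $\theta(y/t)$ and let $t\to\infty$. Since $\int_0^\infty(y\theta)''dy=-1$, that value is $\pi\kappa(s_*)$. ∎

We now pass from local means to almost every $s$. For large $j$, say $j\ge j_0$, put
$$X_j(s)=\int_{2^j}^{2^{j+1}}\big(M(r,s)-\kappa(s)\big)\frac{dr}r .$$
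These functions are uniformly bounded. Let $\mathbb E_q$ denote averaging over the dyadic intervals of length $2^{-q}$. Lemma 5.1(i) gives
$$\|X_j-\mathbb E_qX_j\|_{L^1(I)}\le C2^{-(q-j)/2}\qquad(q\ge j).$$

Fix $\delta>0$. There is an integer $l$ such that $|\mathbb E_{j-l}X_j|\le\delta$ on $I$ for all large $j$. To see this, split $[2^j,2^{j+1}]$ into intervals $[r_0,r_0+2^l]$ and apply Lemma 5.1(ii) with $\ell=2^l$ and $\ell'=r_02^{l-j}$. The weight $1/r$ is asymptotically constant on each of these intervals.

Put $X_j'=X_j-\mathbb E_{j-l}X_j$. For $i\ge j+l$ we have $\mathbb E_{i-l}X_i'=0$, and so
$$\Big|\int_IX_j'X_i'\Big|=\Big|\int_I(X_j-\mathbb E_{i-l}X_j)X_i'\Big|\le C2^{-(i-l-j)/2}.$$
Hence $\|\sum_{j\le J}X_j'\|_{L^2}^2\le C_lJ$. By Chebyshev's inequality and Borel–Cantelli, $J^{-1}\sum_{j\le J}X_j'\to0$ almost everywhere as $J$ runs through the squares. Boundedness extends this to all $J$.

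Thus $\limsup|J^{-1}\sum_{j\le J}X_j|\le\delta$ almost everywhere. Letting $\delta\to0$ along a sequence, we obtain for almost every $s$
$$\frac1{\log r}\int_{2^{j_0}}^rM(t,s)\frac{dt}t\to\kappa(s).$$

For fixed $s$, all but finitely many eigenvalues with $\operatorname{Re}k>1$ have $|\operatorname{Im}k|<L$, by (C) and Proposition 3.3(b). For these,
$$\int\varphi(\operatorname{Re}k-t)\,t^{-d}dt=|k|^{-d}+O(|k|^{-d-1}).$$
By Theorem 3, the integral of $M$ therefore differs from the sum in (1.3) by $O(1)$. This proves (1.3).

The imaginary parts are bounded, so $N_{\rm nr}(r)=o(r^d)$ would make the sum $o(\log r)$. This proves the $\limsup$ assertion. Subtracting (1.3) at $r^{1-\delta}$ from (1.3) at $r$ gives $N_{\rm nr}(r)\ge r^{d(1-\delta)}$ for large $r$.

Finally, isolated eigenvalues of finite multiplicity are stable under perturbation of $n$. So for each $J$, the admissible indices with at least $J$ non-real eigenvalues in $\operatorname{Re}k>1$ form an open set. Each of these sets is dense by what we have proved, and Baire's theorem completes the proof. ∎

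## 6. Star-shaped domains: proof of (1.1) and (1.2)

Assume the hypotheses of Theorem 1. Then $\Gamma$ is a radial graph, hence connected, and $\epsilon(n-1)>0$ throughout $\Omega$. In particular $\epsilon(\tau_1-\tau_2)=|\tau_1-\tau_2|$. Let $I$ be a small interval around $1$, so that the hypotheses also hold for $s^2n$ with $s\in I$.

Eigenpairs are smooth up to $\Gamma$, with estimates locally uniform in $(k,s)$. Indeed, put $q_1=k^2s^2n$, $q_2=k^2$ and $v=u_1-u_2$. Near $\Gamma$ we have $u_2=(q_2-q_1)^{-1}(\Delta+q_1)v$. So $v$ solves a fourth-order elliptic equation there, with zero Dirichlet data.

For real $q$ and $(\Delta+q)u=0$, Rellich's identity reads
$$\int_\Omega(2q+x\cdot\nabla q)|u|^2=\int_\Gamma\Big(\operatorname{Re}\big[(2x\cdot\nabla\bar u+(d-2)\bar u)\partial_\nu u\big]+(x\cdot\nu)\big(q|u|^2-|\nabla u|^2\big)\Big).$$
Apply it to the two components of an eigenpair with real $k$, and subtract. Their values and gradients agree on $\Gamma$, so
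$$[\mathbf u,\mathbf u]:=\int_\Omega\big(s^2n|u_1|^2-|u_2|^2\big)=\frac12\int_\Gamma(x\cdot\nu)(s^2n-1)|u_2|^2-\frac{s^2}2\int_\Omega(x\cdot\nabla n)|u_1|^2.\tag{6.1}$$

Thus $\epsilon[\mathbf u,\mathbf u]\ge0$. Call $\mathbf u$ *degenerate* if equality holds. If $n$ is not constant, then $x\cdot\nabla n\ne0$ on an open set, and unique continuation shows that degenerate pairs vanish. If $n$ is constant, degeneracy means $u_1|_\Gamma=u_2|_\Gamma=0$. In both cases $Z(r)$ counts the degenerate pairs.

**Lemma 6.1.** *Let $k_0>0$ be an eigenvalue for $n$. Let $a$ be the dimension of its eigenspace and $b$ that of its degenerate subspace. Then its algebraic multiplicity is $a+2b$. For real $s$ near $1$, the real eigenvalues for $s^2n$ near $k_0$ have total geometric multiplicity $a$.*

*Proof.* The family
$$\mathcal L(k,s)\mathbf u=(-\Delta u_1-k^2s^2nu_1,\ \Delta u_2+k^2u_2),\qquad\mathbf u\in\mathcal D,$$
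equals $\operatorname{diag}(s^2n,-1)(A_{s^2n}-k^2)$. It is Fredholm of index zero near $(k_0,1)$, and symmetric in $L^2\oplus L^2$ for real parameters.

Its Schur complement on $\ker\mathcal L(k_0,1)$ is a holomorphic $a\times a$ matrix $\mathcal M(k,s)$, Hermitian for real arguments. At $(k_0,1)$ this matrix vanishes, and its derivatives are the forms
$$\partial_k\mathcal M=-2k_0[\mathbf u,\mathbf u],\qquad\partial_s\mathcal M=-2k_0^2\int n|u_1|^2<0.$$

By Weierstrass preparation, $\det\mathcal M$ is a nonvanishing factor times a monic polynomial of degree $a$ in $s$. For real $k$ its roots are real, because
$$\operatorname{Im}\langle\mathcal L\mathbf u,\mathbf u\rangle=-k^2\operatorname{Im}(s^2)\int n|u_1|^2.$$
Their Puiseux series therefore have no fractional powers, and the roots are analytic functions $s_1(k),\dots,s_a(k)$.

The algebraic multiplicity of $k_0$ is $\operatorname{ord}_{k_0}\det\mathcal M(\cdot,1)=\sum_i\operatorname{ord}_{k_0}(s_i-1)$. Comparing lowest-order terms gives
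$$\det(\alpha\,\partial_k\mathcal M+\sigma\,\partial_s\mathcal M)=\text{const}\cdot\prod_i\big(\sigma-s_i'(k_0)\alpha\big).$$
Since $\partial_s\mathcal M$ is definite and $\partial_k\mathcal M$ has nullity $b$, exactly $b$ branches have $s_i'(k_0)=0$.

Along such a branch, choose an analytic family of eigenpairs $\mathbf u(k)$ with $\mathbf u(k_0)\ne0$. Differentiating the equation gives, for real $k$,
$$s_i'(k)=-\frac{[\mathbf u(k),\mathbf u(k)]}{k\,s_i(k)\int n|u_1(k)|^2}.\tag{6.2}$$
So $\mathbf u(k_0)$ is degenerate, $n$ is constant, and $u_2(k_0)$ is a Dirichlet eigenfunction.

The derivative $\dot u_2=\partial_ku_2(k_0)$ satisfies $(\Delta+k_0^2)\dot u_2=-2k_0u_2(k_0)$. Its trace is nonzero, since otherwise pairing this equation with $u_2(k_0)$ would give $u_2(k_0)=0$. By (6.1) and (6.2), $s_i'$ vanishes to order exactly two. The algebraic multiplicity is therefore $(a-b)+3b$.

Every $s_i-1$ has order one or three at $k_0$, so every branch is locally strictly monotone. Since $\partial_s\mathcal M$ stays definite, $\dim\ker\mathcal M(k,s)$ at a nearby real point equals the number of branches through that point. This proves the last assertion. ∎

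Lemma 6.1 gives $N=N_{\rm nr}+N_{\mathbb R}+2Z$. So (1.2) follows from (1.1) and Theorem 3.

**Proof of (1.1).** Let $h=1/r$. By (A), we can choose $r'\in[r,r+1]$ and $r''\in[2r,2r+1]$ that are not eigenvalues and lie at distance more than $h^d$ from $\Sigma_1\cup\Sigma_2$. By Lemma 6.1, the geometric count of real eigenvalues in $(r',r'')$ is unchanged when $n$ is replaced by $s^2n$ with $s$ sufficiently close to $1$. So are the two Dirichlet counts.

We choose such an $s$ for which $s^{-1}\Sigma_1$, $\Sigma_2$ and the set of transmission eigenvalues are pairwise disjoint. This excludes only countably many $s$. Indeed, fix $k\in\Sigma_2$. By Green's formula, the components $u_1$ of eigenpairs at this $k$ for distinct values of $s$ are orthogonal in $L^2(n\,dx)$. So only countably many $s$ occur. The same argument applies to $u_2$ when $sk\in\Sigma_1$ is fixed. For the chosen $s$ there are no nonzero degenerate pairs.

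Away from its poles, the self-adjoint operator $H(k)=-\epsilon T(sk,k)$ is a compact perturbation of $-\epsilon m\ge c_0$. Let $\iota(k)$ be its number of negative eigenvalues. By (3.3), $H$ is positive on the range of $Q$ at $k=r',r''$. Therefore
$$\iota(r'),\ \iota(r'')\le\operatorname{rank}\Pi=O(r^{d-1}).$$
The index $\iota$ changes only at transmission eigenvalues and at poles.

*At a transmission eigenvalue.* Let $0\ne f\in\ker H(k)$, and let $\mathbf u$ be the eigenpair with trace $\Lambda f$. Green's formula gives $\langle H'(k)f,f\rangle=2hk\epsilon[\mathbf u,\mathbf u]>0$. So $\iota$ decreases by the geometric multiplicity.

*At a pole $k_0$ from medium $j$.* The residue of $S_j$ is nonnegative. Its range $\mathcal R$ is spanned by the functions $\Lambda\partial_\nu e$, with $e$ in the Dirichlet eigenspace. By unique continuation, $\dim\mathcal R$ is the Dirichlet multiplicity.

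The compression to $\mathcal R^\perp$ of the regular part of $H$ at $k_0$ is invertible. Indeed, for $f\in\mathcal R^\perp$ the Dirichlet solution with data $\Lambda f$ extends holomorphically to $k_0$. If $f\ne0$ were in the kernel of the compression, adding a Dirichlet eigenfunction would match the two normal derivatives. Then $k_0$ would be a transmission eigenvalue, which we have excluded.

Taking a Schur complement now shows that $\iota$ jumps by $\epsilon\dim\mathcal R$ for $j=1$ and by $-\epsilon\dim\mathcal R$ for $j=2$.

Adding all the jumps gives
$$N_{\mathbb R}(r'')-N_{\mathbb R}(r')=\epsilon\,(N_1-N_2)\Big|_{r'}^{r''}+O(r^{d-1}).$$
By (A) and Proposition 3.3(c), we may replace $r',r''$ by $r,2r$. Dyadic summation proves (1.1). ∎

## 7. Degenerate pairs cannot exhaust the count

To finish the proof of Theorem 1, it remains to show, for constant $n$, that
$$\limsup r^{-d}Z(r)<\min(\tau_1,\tau_2).\tag{7.1}$$

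Put $\gamma=\max(n,1/n)^{1/2}>1$. A degenerate pair consists of two Dirichlet eigenfunctions $e,e'$ of $-\Delta$ with the same normal derivative. Their frequencies are $\omega=k\min(1,\sqrt n)$ and $\gamma\omega$. Call such an $e$ *matched*; it determines $e'$.

Choose an orthonormal Dirichlet eigenbasis $(e_i)$, with frequencies $\omega_i$, that contains a basis of each matched subspace. Suppose (7.1) fails. Then, along a sequence $r\to\infty$,
$$\text{all but }o(r^d)\text{ of the }e_i\text{ with }\omega_i\le r\text{ are matched.}\tag{7.2}$$
We show that this forces $\Omega$ to be a ball, and then exclude the ball.

### Step 1: chords near the normal make equal angles

Put $\psi_i=\omega_i^{-1}\partial_\nu e_i$. Rellich's identity gives $\int_\Gamma(x\cdot\nu)|\psi_i|^2=2$, so the $\psi_i$ are bounded in $L^2$. We use two known results.

* **Boundary Weyl law** [HZ, Lemma 1.2]. For $a\in C_c^\infty(T^*\Gamma)$, the mean of $\langle\operatorname{Op}_{1/\omega_i}(a)\psi_i,\psi_i\rangle$ over $\omega_i\le r$ tends to $c_\Omega\int a\,(1-|\eta|^2)_+^{1/2}\,dx\,d\eta$, where $c_\Omega>0$.

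* **Transport equation** [GL, Theorem 2.3]; see also [Bu]. Suppose a sequence of normalized Dirichlet eigenfunctions, extended by zero, has semiclassical measure $\mathfrak m$, and its scaled normal derivatives have measure $\mathfrak n$. For test functions $b$ vanishing near the glancing directions,
$$\int2\xi\cdot\partial_xb\,d\mathfrak m=\int_{|\eta|<1}\frac{b(x,\xi_+)-b(x,\xi_-)}{2\sqrt{1-|\eta|^2}}\,d\mathfrak n,\qquad\xi_\pm=\eta\pm\sqrt{1-|\eta|^2}\,\nu.$$

A *chord* is a segment with endpoints on $\Gamma$ and interior in $\Omega$. Near a chord transversal at both ends, the billiard map $\beta$ is a local symplectic diffeomorphism of $\{|\eta|<1\}$. Let $q$ be smooth and supported near the initial point of the chord in $T^*\Gamma$, and put
$$a=(q-q\circ\beta^{-1})(1-|\eta|^2)^{-1/2}.$$
Choose $b$ constant along the nearby chords, with initial value $q$. The transport equation gives $\int a\,d\mathfrak n=0$ for every such measure $\mathfrak n$.

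If $e_i$ is matched, Rellich's identity shows that $\gamma e_i'$ is normalized. Its frequency is $\gamma\omega_i$ and its scaled normal derivative is again $\psi_i$. Hence
$$\langle\operatorname{Op}_{1/(\gamma\omega_i)}(a)\psi_i,\psi_i\rangle\to0$$
along the matched indices. Apply (7.2) and the boundary Weyl law to the symbol $a(x,\eta/\gamma)$. After changing variables, we obtain
$$\int q\,(f-f\circ\beta)\,dx\,d\eta=0,\qquad f=\Big(\frac{(1-\gamma^2|\eta|^2)_+}{1-|\eta|^2}\Big)^{1/2}.$$
So $f\circ\beta=f$. As a function of $|\eta|$, $f$ is strictly decreasing on $[0,1/\gamma]$ and zero afterwards. We conclude:

> $(*)$ A transversal chord that makes an angle less than $\arcsin(1/\gamma)$ with the normal at one end makes the same angle with the normal at the other end.

### Step 2: property $(*)$ forces a ball

For $x\in\Gamma$, let $y=x-\ell(x)\nu(x)$ be the first point where the inward normal ray meets $\Gamma$.

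This chord is transversal at $y$. Suppose it is not. Rays from $x$ aimed at exterior points close to $y$ form an open set of directions, and they first meet $\Gamma$ near $y$, almost tangentially. By Sard's theorem, some of them meet it transversally. This contradicts $(*)$.

So $\ell$ is smooth, and $\nu(y)=-\nu(x)$ by $(*)$. Let $W=d\nu$ be the shape operator. The tangent spaces at $x$ and $y$ coincide. Differentiating $y=x-\ell\nu(x)$ and $\nu(y)=-\nu(x)$ therefore gives
$$d\ell=0,\qquad W_y(1-\ell W_x)=-W_x.$$

For all $(x',y')\in\Gamma\times\Gamma$ near $(x,y)$, property $(*)$ says that
$$(y'-x')\cdot\big(\nu(x')+\nu(y')\big)=0.$$
The mixed second derivative of this identity at $(x,y)$ gives $W_x=W_y$. Hence $W_x(2-\ell W_x)=0$, and every principal curvature is $0$ or $2/\ell$.

At a point of $\Gamma$ farthest from the origin, all principal curvatures are positive. By continuity and connectedness, $W=2/\ell$ everywhere. Thus $\Gamma$ is a sphere.

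### Step 3: the ball

Scale to the unit ball, and put $\alpha=l+d/2-1$. If a matched eigenfunction of frequency $\omega$ has a nonzero spherical harmonic component of degree $l$, then
$$J_\alpha(\omega)=J_\alpha(\gamma\omega)=0.$$

The function $x^{1/2}J_\alpha(cx)$ solves $y''+\big(c^2-(\alpha^2-\frac14)x^{-2}\big)y=0$. Let $x\to\infty$ with $t=\alpha/x$ in a compact subset of $(0,1)$. By Sturm comparison, for $c=1$ and $c=\gamma$ its consecutive zeros near $x$ have spacing $\pi(c^2-t^2)^{-1/2}+o(1)$.

Choose a nontrivial compact interval of values of $t$ on which $\big((\gamma^2-t^2)/(1-t^2)\big)^{1/2}$ is never an integer. In this sector, two consecutive large zeros of $J_\alpha(x)$ cannot both be zeros of $J_\alpha(\gamma x)$.

The part of the sector with $r/2\le x\le r$ contains at least $c'r$ degrees $l\asymp r$ having at least $c'r$ zeros each, for some $c'>0$. Each of these zeros carries a space of spherical harmonics of dimension $\asymp r^{d-2}$. Therefore the matched subspaces with $\omega\le r$ have total codimension at least $c''r^d$, with $c''>0$, for all large $r$. This contradicts (7.2).

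This proves (7.1), which together with (1.2) completes the proof of Theorem 1. ∎

## References

[Bu] N. Burq, *Quantum ergodicity of boundary values of eigenfunctions: a control theory approach*, Canad. Math. Bull. 48 (2005), 3–15.

[CGH] F. Cakoni, D. Gintides, H. Haddar, *The existence of an infinite discrete set of transmission eigenvalues*, SIAM J. Math. Anal. 42 (2010), 237–255.

[CV] F. Cakoni, M. S. Vogelius, *Transmission eigenvalues and non-scattering*, arXiv:2602.06250.

[Ch] T. Christiansen, *Several complex variables and the distribution of resonances in potential scattering*, Comm. Math. Phys. 259 (2005), 711–728.

[CLM] D. Colton, Y.-J. Leung, S. Meng, *Distribution of complex transmission eigenvalues for spherically stratified media*, Inverse Problems 31 (2015), 035006.

[GL] P. Gérard, É. Leichtnam, *Ergodic properties of eigenfunctions for the Dirichlet problem*, Duke Math. J. 71 (1993), 559–607.

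[HZ] A. Hassell, S. Zelditch, *Quantum ergodicity of boundary values of eigenfunctions*, Comm. Math. Phys. 248 (2004), 119–168.

[LV] E. Lakshtanov, B. Vainberg, *Sharp Weyl law for signed counting function of positive interior transmission eigenvalues*, SIAM J. Math. Anal. 47 (2015); arXiv:1401.6213.

[LU] J. Lee, G. Uhlmann, *Determining anisotropic real-analytic conductivities by boundary measurements*, Comm. Pure Appl. Math. 42 (1989), 1097–1112.

[LC] Y.-J. Leung, D. Colton, *Complex transmission eigenvalues for spherically stratified media*, Inverse Problems 28 (2012), 075005.

[PV1] V. Petkov, G. Vodev, *Asymptotics of the number of the interior transmission eigenvalues*, J. Spectr. Theory 7 (2017), 1–31; arXiv:1403.3949.

[PV2] V. Petkov, G. Vodev, *Localization of the interior transmission eigenvalues for a ball*, Inverse Probl. Imaging 11 (2017), 355–372.

[PS] H. Pham, P. Stefanov, *Weyl asymptotics of the transmission eigenvalues for a constant index of refraction*, Inverse Probl. Imaging 8 (2014), 795–810.

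[PK] L. Pieronek, A. Kleefeld, *On trajectories of complex-valued interior transmission eigenvalues*, arXiv:2205.11596.

[SV] Yu. Safarov, D. Vassiliev, *The Asymptotic Distribution of Eigenvalues of Partial Differential Operators*, Amer. Math. Soc., 1997.

[V] G. Vodev, *High-frequency approximation of the interior Dirichlet-to-Neumann map and applications to the transmission eigenvalues*, Anal. PDE 11 (2018), 213–236; arXiv:1701.04668.
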